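\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Almost all BMW groups are virtually simple]
{Almost all Burger--Mozes--Wise groups\\ are virtually simple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that almost every group $\Gamma < \Aut(\cT_m)\times\Aut(\cT_n)$ acting simply transitively on the vertices of a product of two regular trees has a simple subgroup of index $4$, which is an amalgamated product of free groups. Concretely, the exceptions make up a proportion $O(1/\min(m,n))$ of the conjugacy classes of such groups. This proves a conjecture of Lazarovich, Levcovitz and Margolis. It follows that for $m\le n$ there are $n^{(1/2+o(1))mn}$ such groups up to commensurability.
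\end{abstract}
\maketitle

\section{Introduction} \label{Intro}
Neumann asked in \cite{Neumann} whether an amalgam of two free groups of finite rank over a subgroup of finite index can be simple. Burger and Mozes \cite{BMI,BMII} found such amalgams among the lattices in products of two trees. Their examples have finite index in what are now called \emph{BMW groups of degree $(m,n)$}, after Burger, Mozes and Wise: subgroups of $\Aut(\cT_m)\times\Aut(\cT_n)$ acting simply transitively on the vertices of $\cT_m\times\cT_n$, where $\cT_d$ is the $d$-regular tree. Much smaller examples followed, among them a simple amalgam $F_9\ast_{F_{81}}F_9$ due to Rattaggi \cite{Rat} and a simple amalgam $F_3\ast_{F_{11}}F_3$ due to Radu \cite{Radu}. These constructions start from a particular non-residually finite lattice, such as the one of Wise \cite{Wise}, and embed it in a lattice to which the normal subgroup theorem of Burger--Mozes applies. They leave open whether simplicity is the exception or the rule.

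Lazarovich, Levcovitz and Margolis conjectured in \cite[Section~1]{LLM} that it is the rule: the proportion of virtually simple groups among the conjugacy classes of BMW groups of degree $(m,n)$ should tend to $1$ as $m,n\to\infty$. Computations in small degrees \cite{RatI,Radu} point in this direction. The closest results are those of \cite{LLM} itself. There, the number of commensurability classes of BMW groups, and of virtually simple ones, is placed between $(mn)^{\alpha mn}$ and $(mn)^{\beta mn}$ for some $0<\alpha<\beta$, in response to a problem of Caprace \cite[Problem~4.26]{Cap}. Moreover, the groups in a special random model with $n>m^5$ are shown to be hereditarily just-infinite with high probability. As far as we know, it was not even known that most BMW groups are irreducible.

We prove the conjecture, with no restriction on the relative size of $m$ and $n$, and we show that the simple subgroup almost always has the smallest possible index $4$. We also obtain the exact exponent in Caprace's problem. The proof has two ingredients. The first is a criterion for the absence of finite quotients which does not require any prescribed sublattice. The second is an analysis of a uniformly random BMW presentation by switchings, a standard method for random regular graphs (see \cite{Wor}). It shows that the generators are almost always involutions, and that a positive proportion of the relations then have the form $aba=b'$. These relations provide the conjugations on which our criterion depends. For background on lattices in products of trees, see \cite{BMII}, \cite{Cap} and \cite{Radu}.

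\section{Definition of the groups $\Gamma$ and $\Lambda$} \label{Def}
Throughout, $A$ and $B$ are disjoint sets of sizes $m$ and $n$, where $3\le m\le n$. We view $A\times B$ as a board of \emph{cells}, with rows indexed by $A$ and columns indexed by $B$. Among permutations, we count the identity as an involution.

A \emph{type} $\iota$ consists of an involution of $A$ and an involution of $B$, both written $x\mapsto\bar x$. A \emph{datum} consists of a type and two commuting involutions $\sigma,\tau$ of the board such that, for each cell $(a,b)$,
\begin{equation}\label{eq:datum}
\sigma(a,b)=(\bar a,b'),\qquad \tau(a,b)=(a',\bar b)\qquad\text{for some } a'\in A,\ b'\in B .
\end{equation}
It defines the group
\[
\Gamma=\langle A\cup B\mid x\bar x=1 \ \ (x\in A\cup B),\quad ab'=ba' \ \ ((a,b)\in A\times B)\rangle .
\]
Geometrically, a cell is a corner of a square, and $\sigma,\tau$ lead to the two adjacent corners. These are the data of \cite[Section~3.1]{Radu} in another notation, the set $R$ used there being the set of quadruples $(a,b',\overline{a'},\bar b)$. As explained there, $\Gamma$ is a BMW group of degree $(m,n)$, and the conjugacy classes of BMW groups in $\Aut(\cT_m)\times\Aut(\cT_n)$ correspond bijectively to the orbits of $\Sym(A)\times\Sym(B)$ on the set of data. (If $m=n$, one may also allow the two trees to be exchanged. This changes numbers of classes by a factor at most $2$ and does not affect our theorem.)

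A \emph{tile} of type $\iota$ is a non-empty set of cells, together with two commuting involutions $\sigma,\tau$ of this set which satisfy \eqref{eq:datum} and generate a transitive group. Thus a datum of type $\iota$ is a partition of the board into tiles. A tile has $1$, $2$ or $4$ cells, and a tile containing $(a,b)$ is determined by $(a',b')$. In a tile of size $2$, one of $\sigma$, $\tau$, $\sigma\tau$ is trivial. Hence
\begin{equation}\label{eq:tiles}
\text{a cell lies in at most $1$, $3n$, $n^2$ tiles of size $1$, $2$, $4$, respectively.}
\end{equation}

We call a datum and its group \emph{involutive} if the type is trivial, that is, $\bar x=x$ for all $x$. The tiles are then the rectangles $\{a,a'\}\times\{b,b'\}$, where $a=a'$ and $b=b'$ are allowed. Putting $\alpha_a(b)=b'$ and $\beta_b(a)=a'$, we get involutions $\alpha_a\in\Sym(B)$ and $\beta_b\in\Sym(A)$ such that
\begin{equation}\label{eq:rel}
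ab=\alpha_a(b)\,\beta_b(a)\quad\text{in }\Gamma .
\end{equation}
The \emph{local groups}, which vertex stabilizers induce on the neighbours of a vertex in $\cT_m$ and in $\cT_n$, are
\[
P_h=\langle\beta_b : b\in B\rangle<\Sym(A),\qquad P_v=\langle\alpha_a : a\in A\rangle<\Sym(B),
\]
see \cite[Section~2]{LLM}. The set $B_a=\{b\in B:\beta_b(a)=a\}$ is invariant under $\alpha_a$, and
\begin{equation}\label{eq:conj}
aba^{-1}=\alpha_a(b)\quad\text{for all } b\in B_a .
\end{equation}
By a \emph{tuple} we mean an ordered $9$-tuple of distinct elements of $B$. The \emph{tuple graph} of an involutive datum has the tuples as vertices, and joins $u$ to $\alpha_a(u)$ whenever all entries of $u$ lie in $B_a$.

For any datum, let $\Lambda$ be the kernel of the epimorphism $\Gamma\to(\mathbb Z/2\mathbb Z)^2$ which sends $A$ to $(1,0)$ and $B$ to $(0,1)$. It is torsion-free \cite[Lemma~3.1]{Radu}. The stabilizer in $\Lambda$ of a vertex of $\cT_m$ acts freely on $\cT_n$, with a quotient graph having two vertices and $n$ edges, so it is free of rank $n-1$. If the local groups contain the alternating groups, then the quotient of either tree by $\Lambda$ is a single edge, and
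\[
\Lambda\cong F_{n-1}\ast_{F_{m(n-2)+1}}F_{n-1}\cong F_{m-1}\ast_{F_{n(m-2)+1}}F_{m-1}.
\]
For $m=n=10$, this is the shape $F_9\ast_{F_{81}}F_9$ of the amalgams in \cite{Rat}.

\section{Results and Proofs} \label{Res}
The following theorem describes a typical BMW group.

\begin{Theorem}\label{Thm}
There is an absolute constant $C$ such that the following holds for all $n\ge m\ge3$.
\begin{itemize}
\item[$(1)$] For all but a proportion at most $C/m$ of the conjugacy classes of BMW groups $\Gamma$ of degree $(m,n)$, the group $\Gamma$ is involutive, its local groups contain $\Alt(A)$ and $\Alt(B)$, and its subgroup $\Lambda$ of index $4$ is simple.
\item[$(2)$] The number of abstract commensurability classes of BMW groups of degree $(m,n)$ is $n^{(1/2+o(1))mn}$ as $m\to\infty$, uniformly in $n$. The same is true for virtually simple BMW groups.
\end{itemize}
\end{Theorem}

From now on we may and do assume that $m$ exceeds a large absolute constant. The letters $c,C$ denote positive absolute constants which may change from line to line, and all constants implied by $O(\cdot)$ are absolute. We deduce the theorem from three propositions, which are proved afterwards.

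\begin{Proposition}\label{Crit}
Suppose that an involutive datum satisfies the following conditions.
\begin{itemize}
\item[(C1)] The tuple graph is connected.
\item[(C2)] $P_h$ contains $\Alt(A)$.
\item[(C3)] There are $a\ne a'$ in $A$, $k\in B$ and $u_1,\dots,u_4\in B_a\cap B_{a'}$ such that $\beta_k(a)=a'$ and the eight elements $\alpha_a(u_i)$, $\alpha_{a'}(u_i)$ are distinct.
\end{itemize}
Then $P_v$ contains $\Alt(B)$, and $\Lambda$ is simple.
\end{Proposition}

\begin{Proposition}\label{Typ}
A uniformly random involutive datum satisfies {\rm(C1)}, {\rm(C2)} and {\rm(C3)} with probability $1-O(1/m)$.
\end{Proposition}

Let $N=N(m,n)$ be the number of all data and $Z=Z(m,n)$ the number of involutive data. For $g\in\Sym(A)\times\Sym(B)$, let $\Fix(g)$ be the set of data fixed by $g$.

\begin{Proposition}\label{Count}
We have $N-Z=O(Z/n)$ and $\sum_{g\ne1}|\Fix(g)|=O(Z/n)$.
\end{Proposition}

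\begin{proof}[Proof of Theorem~\ref{Thm}]
$(1)$ Let $\mathcal E$ be the set of data which are not involutive or violate one of (C1)--(C3). Propositions~\ref{Typ} and~\ref{Count} give $|\mathcal E|=O(Z/m)$. By the orbit counting lemma, the number of orbits in $\mathcal E$ is at most
\[
\frac1{m!\,n!}\Big(|\mathcal E|+\sum_{g\ne1}|\Fix(g)|\Big)=O\Big(\frac1m\cdot\frac Z{m!\,n!}\Big).
\]
There are at least $Z/(m!\,n!)$ orbits in all, and Proposition~\ref{Crit} applies to those outside $\mathcal E$.

$(2)$ By Proposition~\ref{Count}, there are $(1+o(1))Z/(m!\,n!)$ conjugacy classes. We will see in \eqref{eq:Z} that $(n/e)^{mn/2}\le Z\le(4n)^{mn/2}$. Since $m!\,n!\le n^{2n}=n^{o(mn)}$, the number of conjugacy classes is $n^{(1/2+o(1))mn}$. This gives the upper bound. An involutive BMW group with primitive local groups and simple $\Lambda$ is commensurable with at most $2(m!\,n!)^2$ conjugacy classes of involutive BMW groups of the same degree; this is deduced in \cite[Section~3]{LLM} from a rigidity theorem of \cite{BMZ}. Together with part~(1), it gives the lower bound.
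\end{proof}

\subsection{A criterion for simplicity}
As in the examples of Wise \cite{Wise} and Burger--Mozes \cite{BMII}, we look for an element which centralizes more in every finite quotient than it does in $\Gamma$.

\begin{proof}[Proof of Proposition~\ref{Crit}]
By (C1) and \eqref{eq:conj}, any tuple can be conjugated entry by entry to any other by a single element of $\Gamma$. The same follows for shorter sequences of distinct elements of $B$. We claim:
\begin{itemize}
\item[$(\ast)$] For all distinct $x,y_1,\dots,y_4\in B$ and every $\pi\in S_4$, there is $g\in\Gamma$ such that $gy_ig^{-1}=y_i$ and $g(xy_ix)g^{-1}=xy_{\pi(i)}x$ for all $i$.
\end{itemize}
It suffices to prove this for one choice of the five letters. Take the elements in (C3), and put $l=\alpha_a(k)$, $v_i=\alpha_a(u_i)$ and $v_i'=\alpha_{a'}(u_i)$. Neither $k$ nor $l$ lies in $B_a\cup B_{a'}$. So $k,u_1,\dots,u_4$ are distinct, and so are the nine letters $l,v_i,v'_i$. Since $ak=la'$, we have
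\[
au_ia=v_i,\qquad a(ku_ik)a=la'u_ia'l=lv_i'l .
\]
Choose $h\in\Gamma$ which commutes with $l,v_1,\dots,v_4$ and conjugates each $v_i'$ to $v'_{\pi(i)}$. Then $g=aha$ satisfies $(\ast)$ for $x=k$ and $y_i=u_i$.

Let $\rho$ be a homomorphism from $\Gamma$ to a finite group, and fix three letters of $B$. Consider the words of even length in these letters in which some letter occurs an odd number of times. Among them, choose $w$ such that the order $d$ of $\rho(w)$ is minimal. Name the letters $x,y,z$ so that $x$ occurs an odd number $t$ of times in $w$.

A word with an even number of letters $x$ is a product of elements $y,z,xyx,xzx$. The last two arise from those letters $y,z$ which are preceded by an odd number of letters $x$. By $(\ast)$, the word $ww$ is therefore conjugate in $\Gamma$ to the word $w'$ obtained from it by exchanging $y$ and $z$ in exactly these positions. Since $t$ is odd, each letter $y$ or $z$ of $w$ is changed in exactly one of the two copies of $w$. Hence $y$ occurs $|w|-t$ times in $w'$, which is an odd number. So $w'$ is again one of the words considered. If $d$ were even, $\rho(w')$ would have order $d/2$. Thus $d$ is odd.

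Now $w^dx$ contains an even number of letters $x$, and so
\[
\rho(x)=\rho(w^dx)\in\rho(\langle y,z,xyx,xzx\rangle).
\]
Apply $(\ast)$ with $y_1=y$, $y_2=z$, two further letters $y_3,y_4$, and $\pi=(3,4)$. The resulting element $g$ centralizes $y,z,xyx,xzx$, so $\rho(g)$ commutes with $\rho(x)$. It also commutes with $\rho(y_3)$. Hence
\[
\rho(xy_3x)=\rho(g\,xy_3x\,g^{-1})=\rho(xy_4x),
\]
that is, $\rho(y_3)=\rho(y_4)$. As all pairs of distinct letters of $B$ are conjugate, $\rho$ is constant on $B$. Its value there commutes with $\rho(a)$, because $au_1a=v_1$. By \eqref{eq:rel} and the transitivity of $P_h$, it follows that $\rho$ is also constant on $A$. Therefore $\rho(\Lambda)=1$.

This shows that $\Lambda$ has no proper subgroup of finite index. In particular, $\Gamma$ is not residually finite, so it is \emph{irreducible}, i.e.\ not virtually a product of two free groups. By (C1), $P_v$ is $9$-transitive, and a $6$-transitive finite permutation group contains the alternating group (see \cite[Chapter~7]{DM}). We now use the normal subgroup theorem of Burger--Mozes (\cite[Propositions~3.3.1, 3.3.2]{BMI} and \cite[Theorem~4.1]{BMII}), in the form stated in \cite[Section~2]{LLM}: if $m,n\ge6$, an irreducible BMW group whose local groups contain the alternating groups is hereditarily just-infinite. Thus every non-trivial normal subgroup of $\Lambda$ has finite index, and $\Lambda$ is simple.
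\end{proof}

\subsection{Random packings}
Let $I(j)$ be the number of involutions of a set of size $j$. The ratios $r_j=I(j)/I(j-1)$ satisfy $r_1=1$ and $r_{j+1}=1+j/r_j$. Let $\varphi_j$ be the positive root of $\varphi^2=\varphi+j$. One checks that $\varphi_{j-1}(\varphi_{j+1}-1)\ge j$, and induction then gives $\varphi_{j-1}\le r_j\le\varphi_j$. In particular $r_j^2\ge j-1+\sqrt j$. We obtain the well-known facts
\begin{equation}\label{eq:inv}
r_j\le r_{j+1},\qquad \sqrt j\le r_j\le2\sqrt j,\qquad \frac{\sqrt{j!}}{I(j)}\le\min\big(1,\,Ce^{-\sqrt j/2}\big).
\end{equation}

Fix any type $\iota$. A tile is \emph{active} if $\tau$ is non-trivial on it. A \emph{packing} $S$ is a set of disjoint active tiles, and the cells which it does not cover are \emph{free}. Let $f_a=f_a(S)$ be the number of free cells in row $a$. Since $\sigma$ matches the covered cells of the rows $a$ and $\bar a$, we have $f_a=f_{\bar a}$. Define
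\[
W(S)=\prod_{a\in A}I(f_a(S)),\qquad Y_\iota=\sum_SW(S),\qquad \PP(S)=W(S)/Y_\iota .
\]
For the trivial type, an involutive datum consists of a packing $S$ and an involution of the free cells of each row. So $Y_\iota=Z$ in that case, and $\PP$ is the law of the set of active tiles of a uniformly random involutive datum. Moreover, $S$ determines all $\beta_b$, the set $B_a$ consists of the columns which are free in row $a$, and
\begin{equation}\label{eq:indep}
\text{given $S$, the restrictions $\alpha_a|_{B_a}$ are independent uniform involutions.}
\end{equation}

We return to an arbitrary type. Let $S'\subset S$ be packings, and let $V$ be the set of cells covered by $S\setminus S'$. From \eqref{eq:inv} and $f(f-1)\cdots(f-j+1)\ge(f/e)^j$ we get
\begin{equation}\label{eq:weight}
(4n)^{-|V|/2}\le\frac{W(S)}{W(S')}\le\prod_{(a,b)\in V}\Big(\frac e{f_a(S')}\Big)^{1/2}.
\end{equation}
Suppose that $(a,b)$ and $(a',\bar b)$ are free in $S'$. Among the active tiles $t$ which can be added to $S'$ and in which $\tau(a,b)=(a',\bar b)$, at most two have size $2$. At most $\min(f_a,f_{a'})$ have size $4$, since $(\bar a,b')$ and $(\overline{a'},\overline{b'})$ must be free as well. As $2e+e^2<13$, summing over these tiles gives
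\begin{equation}\label{eq:birth}
\sum_t\frac{W(S'\cup\{t\})}{W(S')}\le\frac{13}{\sqrt{f_a(S')f_{a'}(S')}} .
\end{equation}

Put $\eta=10^{-7}$ and $\gamma=2\sqrt{n/m}\ge2$. Call a row \emph{rich} if $f_a>\eta n$, and let $\cG$ be the event that all rows are rich. Rich rows stay rich when tiles are removed. For a tile $t$ put $\omega(t)=(e/\eta n)^{|t|/2}$. Then \eqref{eq:weight} gives
\begin{equation}\label{eq:omega}
W(S)\le W(S')\prod_{t\in S\setminus S'}\omega(t)\qquad\text{if } S'\subset S\text{ and } S\in\cG .
\end{equation}

\begin{Lemma}\label{Free}
There is an absolute constant $\delta>0$ such that the following holds for every type.
\begin{itemize}
\item[$(1)$] If $\emptyset\ne R\subset A$, then $\PP\big(\sum_{a\in R}f_a\le\eta n|R|\big)\le\gamma^{-\eta n|R|/8}$. In particular, $\PP(\cG)\ge1-m2^{-\eta n/8}$.
\item[$(2)$] The probability that $q\ge1$ given columns contain no free cell is at most $\gamma^{-cmq}$.
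\item[$(3)$] Let $U_1,\dots,U_k$, with $k\ge m$, be disjoint sets of at most $18$ cells each. The probability that $\cG$ holds and at most $\delta k$ of these sets are entirely free is at most $2^{-ck}$.
\end{itemize}
\end{Lemma}

\begin{proof}
We use the following observation three times. Let $\lambda\ge2$, and suppose that numbers $p_j\in[0,1]$ satisfy
\begin{equation}\label{eq:ladder}
p_j\le\lambda^{-1}\max(p_{j+1},\dots,p_{j+d})\qquad\text{for } 0\le j\le2M .
\end{equation}
By iteration, $\sum_{j\le M}p_j\le(M+1)\lambda^{-M/d}$. This is at most $\lambda^{-M/(2d)}$ if $M$ is large in terms of $d$.

$(1)$ Let $X=\sum_{a\in R}f_a$ and $p_j=\PP(X=j)$. For $b\in B$, let $v_b$ be the sum of $f_{a'}^{-1/2}$ over all $a'$ such that $(a',\bar b)$ is free. Then $\sum_bv_b=\sum_{a'}\sqrt{f_{a'}}\le m\sqrt n$. Since $m\le n$, at least $3n/4$ columns satisfy $v_b\le4\sqrt m$.

Let $X(S)=j\le n|R|/4$. There are at least $n|R|/2$ covered cells $(a,b)$ with $a\in R$ and $v_b\le4\sqrt m$. Mark one of them and remove its tile. The resulting packing $S'$ has $j<X(S')\le j+4$ and $v_b(S')\le4\sqrt m+4\le5\sqrt m$. Conversely, fix $S'$. By \eqref{eq:birth}, the marked packings which lead to $S'$ have total weight at most $W(S')$ times
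\[
\sum_{a\in R,\ f_a>0}f_a\cdot\frac{13\cdot5\sqrt m}{\sqrt{f_a}}\le65\sqrt{m|R|(j+4)},
\]
where $f_a=f_a(S')$. Hence
\[
\tfrac12n|R|\,p_j\le65\sqrt{m|R|(j+4)}\,(p_{j+1}+\dots+p_{j+4}).
\]
If $j\le2\eta n|R|$, then $j+4\le3\eta n|R|$. As $520\sqrt{3\eta}<1/2$, we get \eqref{eq:ladder} with $\lambda=\gamma$, $d=4$ and $M=\eta n|R|$.

$(2)$ Let $\mathcal H$ be the event that at most $m/8$ rows are not rich. By part~(1), it fails with probability at most $2^m\gamma^{-\eta mn/64}$. Let $X$ count the free cells in the given columns, and put $p_j=\PP(\mathcal H,\,X=j)$. If $S\in\mathcal H$ and $X(S)=j\le mq/4$, these columns contain at least $mq/2$ covered cells $x$ such that both $x$ and $\tau x$ lie in rich rows. Mark one and remove its tile. Counting in reverse with \eqref{eq:birth}, we obtain
\[
\tfrac12mq\,p_j\le(j+4)\frac{13m}{\eta n}\,(p_{j+1}+\dots+p_{j+4}).
\]
Since $m/n\le2/\gamma$, this gives \eqref{eq:ladder} with $\lambda=\gamma$, $d=4$ and $M=\eta mq/624$. The probability in question is therefore at most $\gamma^{-M/8}+2^m\gamma^{-\eta mn/64}\le\gamma^{-cmq}$.

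$(3)$ Let $X$ count the sets $U_i$ which are entirely free, and put $p_j=\PP(\cG,\,X=j)$. Mark a set $U_i$ which is not entirely free, and remove all tiles meeting it. This frees at most $72$ cells, so $X$ increases by at least $1$ and at most $72$. By \eqref{eq:tiles}, the sum of $\omega(t)$ over the active tiles through a given cell is at most an absolute constant $C_0$. So \eqref{eq:omega} yields
\[
(k-j)\,p_j\le(j+72)(1+C_0)^{18}\,(p_{j+1}+\dots+p_{j+72}).
\]
For small $\delta$, we get \eqref{eq:ladder} with $\lambda=2$, $d=72$ and $M=\delta k$.
\end{proof}

\subsection{Typical involutive data}
In this subsection the type is trivial. Let $\cG'$ be the event that $\cG$ holds and $|B_a\cap B_{a'}|\ge\delta n$ for all $a\ne a'$. Applying Lemma~\ref{Free}(3) to the $n$ sets $\{a,a'\}\times\{b\}$, we see that $\cG'$ fails with probability $O(m^22^{-cn})$. Proposition~\ref{Typ} is the combination of the next three lemmas. The first one follows the plan of Dixon's theorem on random permutations \cite{Dixon}, which is to exclude the possible subgroups one at a time.

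\begin{Lemma}\label{C2}
Condition {\rm(C2)} holds with probability $1-O(1/m)$.
\end{Lemma}

\begin{proof}
If (C2) fails, then $P_h$ lies in a group $H<\Sym(A)$ of one of the following kinds:
\begin{itemize}
\item[(i)] the stabilizer of a subset of size $j$, where $1\le j\le m/2$;
\item[(ii)] the stabilizer of a non-trivial partition into blocks of equal size;
\item[(iii)] a primitive group which does not contain $\Alt(A)$.
\end{itemize}
In cases (ii) and (iii) put $j=m$. We need two facts about the groups in (iii). They form at most $m^{C\log m}$ conjugacy classes, by Pyber and Shalev \cite{PS}. By a theorem of Jordan, the least number of points moved by a non-trivial element of such a group tends to infinity with $m$ (see \cite[Sections~5.3 and~5.4]{DM}). It follows that there are at most $2m^j$ groups $H$ for each $j$. Moreover, the number $M$ of transpositions outside $H$ is at least $jm/4$ in all three cases. We will show that
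\begin{equation}\label{eq:H}
\PP(\cG',\,P_h\subset H)\le(\delta m/64)^{-2j}.
\end{equation}
Summing over $H$ then proves the lemma.

Let $S\in\cG'$ have $P_h\subset H$. A \emph{domino} is a tile $\{a,a'\}\times\{b\}$ with $a\ne a'$. Adding it to a packing multiplies $\beta_b$ by the transposition $(a,a')$ of two of its fixed points. Put $L=\lceil8/\delta\rceil$. We add $2j$ new dominoes to $S$, one after another, subject to three rules: their transpositions lie outside $H$; each column receives at most $L$ of them; and in case~(ii), the new dominoes in a column do not cover a whole block.

Initially, at least $\delta nM$ dominoes fit into $S$ and obey the first rule. At any stage, at most $2j/L\le\delta n/4$ columns have received $L$ dominoes, and they account for at most $\delta nM/4$ of these. Each new domino also rules out at most four cells: its own two and, for each of them, possibly the last remaining cell of its block in that column. This excludes at most $8jm\le\delta nM/4$ further dominoes. So there are at least $\delta nM/2$ choices at every step. By \eqref{eq:weight}, the packings obtained from $S$ have total weight at least
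\[
\frac{(\delta nM/2)^{2j}}{(2j)!}\,(4n)^{-2j}\,W(S)\ge(\delta m/64)^{2j}\,W(S).
\]

To prove \eqref{eq:H}, it remains to see that the new packing determines $S$. In a given column, the new involution is $\beta'=\beta T$, where $\beta\in H$ is the old one and $T$ is the product of the new transpositions. We recover $T$ from $\beta'$ and $H$.

In case~(i), $T$ consists of the transpositions of $\beta'$ which lie outside $H$.

In case~(ii), let $(x,y)$ be a transposition of $\beta'$ with $x$ and $y$ in different blocks. If it is old, then $\beta$ maps the block of $x$ onto the block of $y$. It has no fixed point there, so $\beta'$ does the same. If $(x,y)$ is new, then $\beta$ fixes $x$ and preserves its block. By the third rule, $\beta'$ maps some point of this block into the block itself. So the two possibilities can be told apart.

In case~(iii), if $\beta_1T_1=\beta_2T_2$ are two such decompositions, then $\beta_2^{-1}\beta_1\in H$ moves at most $4L$ points. It is trivial by Jordan's theorem.
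\end{proof}

Note that a uniform involution of $f$ points fixes a given point with probability $1/r_f\le f^{-1/2}$, and sends it to another given point with probability at most $1/(f-1)$. After some of its orbits have been revealed, it is a uniform involution of the remaining points.

\begin{Lemma}
Condition {\rm(C3)} holds with probability $1-O(1/m)$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{C2}, we may condition on a non-empty packing $S\in\cG'$. Choose $a\ne a'$ and $k$ with $\beta_k(a)=a'$, and any distinct $u_1,\dots,u_4\in B_a\cap B_{a'}$. By \eqref{eq:indep}, the probability that $\alpha_a(u_i)=\alpha_{a'}(u_j)$ is
\[
\sum_y\PP(\alpha_a(u_i)=y)\,\PP(\alpha_{a'}(u_j)=y).
\]
For $y\ne u_j$ the second factor is $O(1/n)$, and for $y=u_j$ both factors are $O(n^{-1/2})$. So the sum is $O(1/n)$.
\end{proof}

\begin{Lemma}
Condition {\rm(C1)} holds with probability $1-O(1/m)$.
\end{Lemma}

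\begin{proof}
We start with an observation on the tuples with entries in a set of at least $n/2$ letters. Call two tuples \emph{disjoint} if they have no common entry. Let $K$ be a symmetric stochastic matrix indexed by these tuples. Suppose that $K$ is constant on disjoint pairs, and that the other entries of each row sum to at most $\varepsilon$. Then
\begin{equation}\label{eq:norm}
\text{$K$ has norm $O(\varepsilon+1/n)$ on the functions with sum zero.}
\end{equation}
Indeed, a proportion $1-O(1/n)$ of the tuples is disjoint from a given one. So the difference between $K$ and the constant stochastic matrix is symmetric, with absolute row sums $O(\varepsilon+1/n)$.

\emph{Case 1: $n\le m^8$.} For each set $Q$ of $18$ columns, apply Lemma~\ref{Free}(3) to the $m$ sets $\{a\}\times Q$. There are at most $m^{144}$ sets $Q$. So with probability $1-O(1/m)$, each of them lies in $B_a$ for at least $\delta m$ rows $a$. Condition on such a packing $S$.

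Let $\Delta_a$ be the orthogonal projection on the space of real functions on tuples which is given by
\[
\langle\psi,\Delta_a\psi\rangle=\frac14\sum_{u\subset B_a}\big(\psi(u)-\psi(\alpha_au)\big)^2 .
\]
The $\Delta_a$ are independent by \eqref{eq:indep}. The tuple graph is connected if $\sum_a\Delta_a$ is positive definite on the functions with sum zero. For disjoint $u,v\subset B_a$, we have $\alpha_au=v$ with probability $I(f_a-18)/I(f_a)\ge(4n)^{-9}$. So if $\psi$ has sum zero, then
\[
\sum_a\EE\langle\psi,\Delta_a\psi\rangle\ge\frac{\delta m}{4(4n)^9}\sum_{u,v\text{ disjoint}}\big(\psi(u)-\psi(v)\big)^2\ge cm\|\psi\|^2 ,
\]
where the last step uses \eqref{eq:norm} with $\varepsilon=0$.

The matrix Chernoff inequality \cite[Theorem~1.1]{Tropp} states the following. Take independent positive semidefinite $d\times d$ matrices of norm at most $1$, whose expected sum has least eigenvalue $\mu$. Then the least eigenvalue of their sum exceeds $\mu/2$ with probability at least $1-de^{-\mu/8}$. We apply it on the functions with sum zero, with $d\le m^{72}$ and $\mu\ge cm$. This settles Case~1.

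\emph{Case 2: $n>m^8$.} Let $D$ be the set of columns which meet a tile of $S$. The sum of $\omega(t)$ over the active tiles meeting a given column is $O(m^2/n)$. By \eqref{eq:omega}, the probability that $\cG$ holds and this column meets at least one, respectively two, tiles of $S$ is $O(m^2/n)$, respectively $O(m^4/n^2)$. Hence, with probability $1-O(1/m)$, we have $|D|\le\sqrt n$ and no column meets two tiles. Condition on such a packing, and let $\mathcal U$ be the set of tuples with entries in $B\setminus D$.

For $x\in B_a$, we have $\alpha_a(x)\in D$ with probability $O(n^{-1/2})$. The probability that this happens for some $x$ in three different rows is $O(nm^3n^{-3/2})=O(1/m)$. Otherwise, each $x\in B$ satisfies $x\in B_a$ and $\alpha_a(x)\notin D$ for all but at most four rows $a$. As $m>36$, every tuple then has a neighbour in $\mathcal U$. It remains to connect the tuples in $\mathcal U$.

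Take two rows $a\ne a'$. Consider the graph on $\mathcal U$ which joins $u$ to those of $\alpha_au$ and $\alpha_{a'}u$ that lie in $\mathcal U$. It is a subgraph of the tuple graph and, ignoring loops, its components are alternating paths or cycles. Let $E$ be the orthogonal projection which averages a function on $\mathcal U$ over each component, and put $K=\EE E$. The law of $E$ is invariant under $\Sym(B\setminus D)$, so $K$ is constant on disjoint pairs.

Fix $u\in\mathcal U$ and let $\ell=\lfloor n^{1/4}\rfloor$. Reveal, one at a time, the images of the entries of $u$ under the alternating words in $\alpha_a,\alpha_{a'}$ of length at most $\ell$. In each of these $18\ell$ steps, the probability of hitting $D$ or a point already found is $O(n^{-1/2})$. So with probability $1-O(n^{-1/4})$, all these points are distinct and lie outside $D$. In that case the component of $u$ has $s\ge\ell$ vertices, and no alternating word of length between $1$ and $\ell$ takes an entry of $u$ to an entry of $u$. As we walk along the component, the times at which a fixed coordinate equals an entry of $u$ are therefore more than $\ell$ apart. So at most $9(s/\ell+1)\le18s/\ell$ vertices of the component are not disjoint from $u$. By \eqref{eq:norm}, $K$ has norm $O(n^{-1/4})$ on the space $V_0$ of functions on $\mathcal U$ with sum zero.

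Now take $37$ disjoint pairs of rows. They give independent projections $E_1,\dots,E_{37}$. Put $V_i=V_{i-1}\cap\operatorname{im}E_i$, and let $\Pi_i$ be the orthogonal projection onto $V_i$. Then $\dim V_i\le\operatorname{tr}(\Pi_{i-1}E_i)$, and so
\[
\EE\dim V_i\le Cn^{-1/4}\,\EE\dim V_{i-1}.
\]
Since $\dim V_0\le n^9$, we get $\EE\dim V_{37}=O(n^{-1/4})=O(1/m)$. If $V_{37}=0$, then $\mathcal U$ lies in one component of the tuple graph.
\end{proof}

\subsection{Other types, and data with symmetries}
We first compare the numbers $Y_\iota$ for different types.

\begin{Lemma}\label{Conv}
There is an absolute constant $\kappa$ such that $Y_\iota\le n^\kappa Y_{\iota'}$ whenever $\iota'$ is obtained from $\iota$ by deleting one transposition.
\end{Lemma}

\begin{proof}
The transposition exchanges two lines of the board, and we call their union the \emph{strip}. Put $\theta=\sigma$ if the lines are rows and $\theta=\tau$ if they are columns. A \emph{rung} is the intersection of the strip with a perpendicular line, so there are at most $n$ rungs. Given a packing of type $\iota$, a \emph{link} is a pair $\{x,\theta x\}$, where $x$ is a covered cell of the strip. Every link joins the two lines. The rungs and links are the edges of a multigraph on the strip. Its components are alternating cycles, and alternating paths ending in two free cells. Let $X$ be the number of cycles.

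We claim that $\EE(X\cdot1_\cG)\le C_1$ for an absolute constant $C_1$. A tile contains at most two links. So it suffices to bound the expected number of tiles $t$ having a link on a cycle. Remove such a tile to get a packing $S'$. By \eqref{eq:omega}, we only have to show that for fixed $S'$, the sum of $\omega(t)$ over all possible $t$ is bounded. If $t$ has one link, this link joins the two ends of one of the at most $n$ paths of $S'$. It lies in at most two tiles of size $2$ and at most $n$ tiles of size $4$. If $t$ has two links, it is one of the $O(n^2)$ tiles of size $4$ inside the strip. So there are $O(n)$ possible tiles of size $2$ and $O(n^2)$ of size $4$, which proves the claim.

By Markov's inequality and Lemma~\ref{Free}(1), we have $\PP(X\le4C_1)\ge1/2$. If $X\le4C_1$, we can destroy all cycles by removing at most $4C_1$ tiles, and this does not decrease $W$. There are at most $n^4$ tiles altogether. So the packings without cycles have total weight at least $\frac12(1+n^4)^{-4C_1}Y_\iota\ge n^{-\kappa}Y_\iota$.

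Take a packing without cycles. To \emph{flip} a rung means to exchange its two cells, transporting the tiles and their involutions. On each path there are exactly two sets of rungs, complementary to each other, whose flipping puts every link inside a single line. Choose the one which omits the first rung of the path, in a fixed ordering of all rungs. The result is a packing of type $\iota'$. Its paths use the same rungs as before, and we recover the original packing by the same rule, now requiring every link to join the two lines. So the construction is injective.

If the lines are columns, no $f_a$ changes. If they are rows $a,\bar a$, the two equal numbers $f_a,f_{\bar a}$ are replaced by two numbers with the same sum. This does not decrease $W$, because $r_j\le r_{j+1}$. Hence $Y_{\iota'}\ge n^{-\kappa}Y_\iota$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Count}]
Let $\iota$ be a non-trivial type which moves $p$ rows and $q$ columns, and let $N_\iota$ be the number of data of this type. A packing is the set of active tiles of a datum only if the $q$ moved columns contain no free cell, since $\tau$ has to fix the free cells. It then remains to choose $\sigma$ on the free cells. This can be done in $I(f_a)$ ways for a row $a=\bar a$, and in $f_a!$ ways for a pair of rows $a\ne\bar a$. Therefore
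\[
\frac{N_\iota}{Y_\iota}=\EE\Big(1_{\{\text{no free cell in a moved column}\}}\prod_{a:\,a\ne\bar a}\frac{\sqrt{f_a!}}{I(f_a)}\Big).
\]
If $q\ge p$, this is at most $\gamma^{-cmq}$ by Lemma~\ref{Free}(2). If $p>q$, we apply Lemma~\ref{Free}(1) to the moved rows. Using \eqref{eq:inv} and $\sqrt{f_a}\ge f_a/\sqrt n$, we get the bound
\[
2^{-\eta np/8}+\big(Ce^{-\eta\sqrt n/2}\big)^p .
\]
As $m\to\infty$, the number $\gamma^m$ exceeds any fixed power of $n$, uniformly in $n$: use $\gamma\ge2$ if $n\le m^2$, and $\gamma\ge n^{1/4}$ otherwise. So in both cases $N_\iota\le n^{-(\kappa+2)(p+q)}Y_\iota$. Lemma~\ref{Conv} now gives $N_\iota\le n^{-2(p+q)}Z$. There are at most $n^{p+q}$ types with given $p$ and $q$, and hence $N-Z=O(Z/n)$.

Next, we bound numbers of tilings. For a fixed type, a set of $s$ cells has at most $z^s$ partitions into tiles, where $z=2\sqrt n$. This follows by induction on $s$, by choosing the tile of the first cell and using \eqref{eq:tiles}, because $z^{-1}+3nz^{-2}+n^2z^{-4}\le1$. On the other hand, we may tile each row separately. Thus
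\begin{equation}\label{eq:Z}
(n/e)^{mn/2}\le I(n)^m\le Z\le(4n)^{mn/2}.
\end{equation}

Now let $g\ne1$ move $p$ rows and $q$ columns. Put $m'=m-p$ and $n'=n-q$. Then $g$ moves
\[
s=pn+qm'\ge\max(pn,qm)\ge m(p+q)/2
\]
cells. If $g$ fixes a datum, it commutes with $\iota$, $\sigma$ and $\tau$. So the datum consists of a datum on the $m'\times n'$ board of fixed cells, a type on the moved lines, and a $g$-invariant tiling of the moved cells.

For a given type, we build such a tiling by repeatedly choosing the tile $t$ of the first uncovered cell $x$ and adding all its translates under $\langle g\rangle$. If $gt=t$, then $gx$ is one of $\sigma x,\tau x,\sigma\tau x$. This leaves at most $3$ tiles of size $2$ and at most $3n$ tiles of size $4$. If $gt\ne t$, the step covers at least $2|t|$ cells. So the choices fall into three classes, of sizes at most $4$, $6n$ and $n^2$, which cover at least $2$, $4$ and $8$ cells, respectively. For $z=2n^{1/4}$ we have $4z^{-2}+6nz^{-4}+n^2z^{-8}\le1$. By induction, there are at most $(2n^{1/4})^s$ invariant tilings of the moved cells.

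There are at most $n^{4n}$ pairs $(g,\iota)$. Hence the elements $g$ with $s\ge mn/4$ contribute at most
\[
n^{4n}(4n)^{mn/2}n^{-mn/16}\le\big(2\sqrt e\,n^{4/m-1/16}\big)^{mn}Z=O(Z/n)
\]
to $\sum|\Fix(g)|$.

Suppose now that $s<mn/4$, so that $m'>3m/4$ and $n'>3n/4$. The numbers $N$ and $Z$ are symmetric in their two arguments, so the first part of the proof gives $N(m',n')\le2Z(m',n')$. We claim that
\begin{equation}\label{eq:growth}
Z(m,n)\ge(c\sqrt n)^sZ(m',n').
\end{equation}
If $m'\le n'$, apply Lemma~\ref{Free}(1) to the small board. Its packings with all rows rich have total weight at least $Z(m',n')/2$. Viewing them as packings of the large board multiplies their weights by at least $(\eta n')^{qm'/2}I(n)^p$, which gives \eqref{eq:growth}. If $m'>n'$, then $m'>3n/4$. We extend an involutive datum by tiling separately each of $q$ new columns of length $m'$, and then each of $p$ new rows. There are $I(m')^qI(n)^p$ ways to do so, which again gives \eqref{eq:growth}.

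It follows that
\[
|\Fix(g)|\le N(m',n')\,n^{p+q}\,(2n^{1/4})^s\le n^{p+q}\,(Cn^{-1/4})^{m(p+q)/2}\,Z .
\]
There are at most $n^{p+q}$ elements $g$ with given $p$ and $q$. So these elements also contribute $O(Z/n)$.
\end{proof}

This completes the proof of Theorem~\ref{Thm}. We end with two remarks on its scope.

\begin{Remark}
The simple groups $\Lambda$ are torsion-free, but the typical group $\Gamma$ is generated by involutions. So the torsion-free BMW groups, which include the groups $\Gamma_i$ of \cite{Rat}, form a vanishing proportion of all BMW groups, and the theorem does not say whether most of \emph{them} are virtually simple. We have also not treated the special random model of \cite{LLM}, for which a separate conjecture is made there.
\end{Remark}

\begin{Remark}
The proof of Proposition~\ref{Crit} only needs $m\ge6$ and $n\ge9$, and conditions (C1)--(C3) can be tested in time polynomial in $n$. Thus, for almost every BMW presentation, the simplicity of $\Lambda$ can be certified in polynomial time, without coset enumeration. Two of the facts which we have quoted on permutation groups, the one on $6$-transitive groups and the bound from \cite{PS}, depend on the classification of finite simple groups.
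\end{Remark}

\end{document}
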